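\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\coinf}{C^\infty_{\rm c}}
\newcommand{\dvol}{d{\rm vol}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}
\title[The Unruh state and the Hawking effect for massive fields]{The Unruh state and the Hawking effect\\ for massive Klein-Gordon fields}
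\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the massive Klein-Gordon equation on static black holes with a non-degenerate horizon, for instance the Schwarzschild spacetime. No spatial symmetry is assumed. We construct the Unruh state and prove that it is a Hadamard state across the event horizon. We then show that if an asymptotically static star collapses to such a black hole, the \emph{in} state converges at late times to the Unruh state. Its renormalized stress-energy tensor converges with all derivatives, and in the asymptotically flat case the limiting energy flux is strictly positive. The proof uses no rate of decay for the field.
\end{abstract}

\maketitle

\section{Introduction \& summary}

\subsection{The \emph{in} state in the presence of a black hole}
G\'erard and Wrochna \cite{GW} proved that a massive Klein-Gordon field on an asymptotically static spacetime has an \emph{in} state, which is the vacuum in the remote past, and that this state satisfies the Hadamard condition. Its stress-energy tensor is therefore well defined. The best known question about the \emph{in} state concerns spacetimes which start out static and in which a black hole forms later. Hawking \cite{Haw} predicted that the state then contains thermal radiation at late times. More precisely, it should converge to the stationary state introduced by Unruh \cite{Un}, which should be regular on the event horizon and carry energy away from the black hole.

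There are thus two problems. The first is to construct the Unruh state and to prove that it is Hadamard across the horizon. This was done by Dappiaggi, Moretti and Pinamonti \cite{DMP} for the massless field on the Schwarzschild spacetime. Later results treat black holes with a positive cosmological constant \cite{BJ,HWZ,Kl} and massless fields on the Kerr spacetime \cite{GHW,HK1,HK2}. These works rely on data at null infinity or on fast decay of classical solutions. Neither is available for a massive field on an asymptotically flat black hole. Massive waves escape to timelike infinity, they are trapped for long times near stable timelike orbits, and even a single angular mode decays only at the non-integrable rate $t^{-5/6}$ \cite{PSV}. To our knowledge the problem has been open for massive scalar fields even on the Schwarzschild spacetime. The recent scattering theory of Molodyk \cite{Mol} concerns massive fields on asymptotically flat spacetimes and not the Unruh state.

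The second problem is the convergence of the \emph{in} state. Fredenhagen and Haag \cite{FH} derived the radiation seen by a distant detector from the Hadamard condition, given suitable decay of classical waves. Bachelot \cite{Ba2} proved convergence of smeared fields in the exterior of a spherical collapsing star with a reflecting surface, and his theorem allows a mass. We refer to \cite{Haf,Dr,Al} for other models, and to \cite{Uni} for a recent physical derivation of the universality of the Unruh state. Convergence of smeared fields in the exterior does not control the stress-energy tensor, and it gives no information at the horizon.

In this paper we solve both problems for the operator
\[
P=-\Box_g+m^2,\quad m>0,
\]
in four dimensions, for static black holes which need not have any spatial symmetry.

\subsection{The Unruh state}\label{ss:unruh}
Let $(\overline\Sigma_+,h)$ be a complete, connected, orientable, non-compact Riemannian $3$-manifold with compact connected boundary $B$. Let $N>0$ be a smooth function on its interior $\Sigma_+$. The exterior of the black hole is
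\[
M_{\rm I}=\rr\times\Sigma_+,\quad g_0=-N^2dt^2+h.
\]
We denote by $\sqrt\rho$ the distance to $B$ and make two assumptions.

\smallskip
\noindent$({\rm hor})$ Near $B$ one has $h=\frac{d\rho^2}{4\rho}+\gamma(\rho)$ and $N^2=\kappa^2\rho\,\nu(\rho,y)$, $y\in B$. Here $\kappa>0$ is a constant and $\nu(0,y)=1$. The metrics $\gamma(\rho)$ on $B$ and the function $\nu>0$ extend smoothly to $\rho>-\rho_*$ for some $\rho_*>0$.

\smallskip
\noindent$({\rm bg})$ Away from $B$, the metric $h$ is of bounded geometry and $N^{\pm1}$ are bounded with all derivatives.

\smallskip
Condition $({\rm hor})$ says that there is a smooth Killing horizon with surface gravity $\kappa$. We denote by $M_0$ the union of $M_{\rm I}$, the future horizon and the black hole region $-\rho_*<\rho<0$, see Subsect.~\ref{ss:geo}. The Killing field $\xi=\p_t$ extends to $M_0$, and we denote its flow by $\phi_s$. The Schwarzschild and sub-extremal Reissner-Nordstr\"om spacetimes are examples. For them $M_0$ extends up to the singularity, resp.\ the Cauchy horizon. We call the black hole \emph{asymptotically flat} if $\Sigma_+$ is $\rr^3$ outside a compact set and $h_{ij}-\delta_{ij}$, $N-1$ are symbols of negative order there.

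On $M_{\rm I}$ we have $P=N^{-2}(\p_t^2+A)$, where
\[
A=-N{\rm div}_h(N\nabla\,\cdot\,)+m^2N^2\quad\hbox{on}\quad \fh=L^2(\Sigma_+,N^{-1}\dvol_h).
\]
The metric $N^{-2}h$ is complete, so $A$ is essentially selfadjoint on $\coinf(\Sigma_+)$. We set
\[
\epsilon=A^{\frac12},\quad \beta=\frac{2\pi}\kappa,\quad n_\beta(\lambda)=\frac1{\e^{\beta\lambda}-1},\quad \alpha_f=\int_\rr\e^{\ii t\epsilon}N^2f(t)\,dt\quad\hbox{for } f\in\coinf(M_{\rm I}).
\]
Let $\chi$ be a smooth function equal to $0$ near $B$ and to $1$ near infinity, and let
\begin{equation}\label{Pi}
\Pi=\slim_{s\to+\infty}\e^{-\ii s\epsilon}\chi\,\e^{\ii s\epsilon}.
\end{equation}
The operator $\Pi$ selects the waves that come in from infinity, and $1-\Pi$ selects those that emerge from the past horizon. The Unruh state is empty in the former and thermal in the latter.

\begin{theorem}\label{main1}
Assume $({\rm hor})$, $({\rm bg})$. Then:
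\begin{enumerate}
\item The spectrum of $\epsilon$ is purely absolutely continuous. The limit \eqref{Pi} exists and is an orthogonal projection commuting with $\epsilon$.
\item There is a quasi-free, $\phi_s$-invariant Hadamard state on $M_0$ whose two-point function satisfies, for real $f\in\coinf(M_{\rm I})$,
\begin{equation}\label{unruh}
\Lambda_{\rm U}(f,f)=\Big(\alpha_f\Big|\,\epsilon^{-1}\big(\tfrac12+n_\beta(\epsilon)(1-\Pi)\big)\alpha_f\Big).
\end{equation}
\item The outward energy flux $\mathcal L$ of this state is non-negative, and $\mathcal L>0$ if $\Pi\neq0$. In particular $\mathcal L>0$ if the black hole is asymptotically flat.
\end{enumerate}
\end{theorem}

\subsection{The Hawking effect}\label{ss:hawking}
Fix $0<\rho_1<\rho_*$. We write the region $\rho\geq-\rho_1$ of $M_0$ as $\rr_\tau\times\Sigma$, where $\xi=\p_\tau$, the slices are spacelike, and $\tau=t$ away from the horizon. Thus $\Sigma$ is a manifold with a compact boundary which lies inside the black hole.

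A \emph{collapse spacetime} is a globally hyperbolic spacetime $(M,g)$ which contains two regions $(-\infty,0]\times\hat\Sigma$ and $[0,\infty)\times\Sigma$. We require that $\{0\}\times\hat\Sigma$ is a spacelike Cauchy surface, that it is the union of $\{0\}\times\Sigma$ and a compact set, and that the following two conditions hold.

\smallskip
\noindent$({\rm in})$ On $(-\infty,0]\times\hat\Sigma$ the slices $t={\rm const}$ are spacelike, and $g=g_0$ outside a fixed compact subset of $\hat\Sigma$. For $t\leq-1$ one has $g=-c_t^2dt^2+h_t$. There are a function $c_{\rm in}>0$, a Riemannian metric $h_{\rm in}$ and $\mu>0$ such that
\[
\p_t^l\p_x^\alpha(c_t-c_{\rm in}),\ \ \p_t^l\p_x^\alpha(h_t-h_{\rm in})\in O(\langle t\rangle^{-\mu-l})\quad\hbox{for all }l,\alpha.
\]

\noindent$({\rm out})$ On $[0,\infty)\times\Sigma$ the slices $\tau={\rm const}$ are spacelike, and $[0,\infty)\times\p\Sigma$ is a spacelike future boundary. One has $g=g_0$ outside a fixed compact subset of $\Sigma$. For some $\delta>0$, all derivatives of $g-g_0$ are $O(\langle\tau\rangle^{-1-\delta})$, also for a slightly larger value of $\rho_1$.

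\smallskip
Condition $({\rm in})$ describes a star which is asymptotically static in the long range sense of \cite{GW}. Condition $({\rm out})$ says that the geometry settles down to the black hole. The collapse itself is arbitrary. We denote by $\langle T\rangle_\Lambda$ the renormalized stress-energy tensor of a Hadamard two-point function $\Lambda$, in any fixed locally covariant prescription.

\begin{theorem}\label{main2}
Let $(M,g)$ be a collapse spacetime and $\Lambda_{\rm in}$ the two-point function of its \emph{in} state. Then as $s\to+\infty$,
\[
\phi_s^*\Lambda_{\rm in}\to\Lambda_{\rm U}\ \hbox{ in }\mathcal D'\big((\rr\times\Sigma^\circ)^2\big),\qquad
\phi_s^*\langle T\rangle_{\Lambda_{\rm in}}\to\langle T\rangle_{\Lambda_{\rm U}}\ \hbox{ in }C^\infty(\rr\times\Sigma).
\]
The second statement also holds for every quadratic Wick polynomial with derivatives.
\end{theorem}

Both states are quasi-free, so all their $n$-point functions converge. The region of convergence contains the event horizon. We prove in fact that the same limit is reached by every Hadamard state which is a vacuum at spatial infinity, see Thm.~\ref{conv}.

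Let us point out the limits of these results. We obtain no rate of convergence. The non-static part of the metric is spatially bounded, so gravitational radiation that reaches infinity is not covered. Rotation is not covered either. A general statement for rotating black holes cannot be expected, since on Kerr spacetimes there are exponentially growing solutions for an open set of masses \cite{SR}.

\subsection{Outline of proofs}
Instead of prescribing data on the past horizon and at infinity, we start from the Hartle-Hawking-Israel state $\Lambda_{\rm H}$, which is Hadamard by a theorem of Sanders \cite{Sa}. It is classical that $\Lambda_{\rm H}$ should differ from $\Lambda_{\rm U}$ by a bath of incoming thermal radiation, see e.g.\ \cite{Ca}. We obtain this bath as a limit. We place thermal radiation far from the black hole at time $0$, which gives a \emph{smooth} bi-solution $w$, and we set
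\[
\Lambda_{\rm U}=\Lambda_{\rm H}-\lim_{s\to+\infty}\phi_s^*w.
\]
In the exterior the limit exists by trace class scattering theory, as in Davies and Simon \cite{DS}. This requires absolute continuity of the spectrum, which we deduce from the presence of the horizon alone. The red-shift estimates of Dafermos and Rodnianski \cite{DR} show that $\phi_s^*w$ is bounded in $C^\infty$ across the horizon, and a Liouville type lemma shows that its limit points are determined by their values in the exterior. So the limit exists in $C^\infty$, and the Hadamard property follows.

For Thm.~\ref{main2} we follow \cite{FH,HWZ} in treating the difference of two Hadamard states as a classical solution. The new observation is that, after removing a local parametrix, the Cauchy data of $\Lambda_{\rm in}-\Lambda_{\rm H}+w$ form a \emph{compact} smoothing operator. Here we use both conclusions of the main theorem of \cite{GW}: the description of the \emph{in} state modulo smoothing operators, and the norm convergence of the limit which defines it. Compactness turns the Riemann-Lebesgue lemma into convergence in $C^\infty$. This is why no decay rate is needed.

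\subsection{Plan of the paper}
Sect.~\ref{s2} recalls the geometry, Hadamard states and the Hartle-Hawking-Israel state. Sect.~\ref{s3} contains the spectral and scattering theory in the exterior. Sect.~\ref{s4} deals with classical solutions across the horizon. The main theorems are proved in Sect.~\ref{s5}. Two auxiliary proofs are given in Appendix~\ref{app}.

\section{Preliminaries}\label{s2}

\subsection{Geometry}\label{ss:geo}
Near $B$ set $V=\sqrt\rho\,\e^{\kappa t}$ and $U=\sqrt\rho\,\e^{-\kappa t}$. Then $\rho=UV$ and
\[
g_0=dU\,dV+\frac{1-\nu}{4\rho}(U\,dV-V\,dU)^2+\gamma(\rho),\qquad \xi=\kappa(V\p_V-U\p_U).
\]
These expressions are smooth for $UV>-\rho_*$. Attaching two copies of $M_{\rm I}$ gives a globally hyperbolic spacetime $M_{\rm K}$ with a static bifurcate Killing horizon and the wedge reflection $(U,V)\mapsto(-U,-V)$. The double $\Sigma_{\rm K}$ of $\overline\Sigma_+$ is a Cauchy surface. We set $M_0=M_{\rm I}\cup\{V>0\}$.

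In the coordinates $v=\kappa^{-1}\log V$, $\rho$, $y$ one has $\xi=\p_v$ and
\begin{equation}\label{ginv}
g_0^{-1}(du,du)=\tfrac4\kappa\,\p_vu\,\p_\rho u+4\rho(\p_\rho u)^2+g_0^{vv}(\p_vu)^2+|\nabla_yu|^2_{\gamma(\rho)}.
\end{equation}
For $C$ large, $d(v-C\rho)$ is timelike for $-\rho_1\leq\rho\leq0$ and for small positive $\rho$. Interpolating between $v-C\rho$ and $t$ gives the function $\tau$ of Subsect.~\ref{ss:hawking}.

A \emph{cap} is a static spacetime $(\rr\times\Sigma_{\rm c},-N_{\rm c}^2dt^2+h_{\rm c})$ such that $(\Sigma_{\rm c},h_{\rm c})$ is complete without boundary, $N_{\rm c}>0$, and $(\Sigma_{\rm c},h_{\rm c},N_{\rm c})$ coincides with $(\overline\Sigma_+,h,N)$ outside compact sets. Caps exist because $B$ bounds a compact $3$-manifold. We define $A_{\rm c}$ and $\epsilon_{\rm c}$ as before. Note that
\begin{equation}\label{gap}
A\geq m^2N^2,\qquad A_{\rm c}\geq m_0^2,\quad m_0=m\inf N_{\rm c}>0.
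\end{equation}
The first inequality shows that $\epsilon^{-1}N$ is bounded, so $\alpha_f\in{\rm Dom}\,\epsilon^{-1}$.

An \emph{end cutoff} is a smooth function $0\leq\chi\leq1$ which equals $1$ near infinity, and which is supported in the open region where $\tau=t$ and all the metrics under consideration agree. We write $\chi_1\prec\chi_2$ if $\chi_2=1$ near $\supp\chi_1$.

\subsection{Hadamard states}
We consider the real scalar field. Let $G$ be the retarded minus the advanced propagator of $P$. A \emph{two-point function} is a bi-solution $\Lambda\in\mathcal D'(M\times M)$ with $\Lambda(\bar f,f)\geq0$ and $\Lambda-\Lambda^\top=\ii G$. It determines a quasi-free state.

Let $\sigma$ be half the squared geodesic distance. The truncated Hadamard parametrix is
\[
H^k_g=\frac1{8\pi^2}\Big(\frac{\Delta^{1/2}}{\sigma}+\sum_{i\leq k}v_i\,\sigma^i\log\sigma\Big),
\]
with the usual $\ii0$ prescription. Its coefficients are symmetric and solve transport equations along geodesics, so they depend smoothly on $g$. In either variable
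\begin{equation}\label{PH}
PH^k_g=a\,\sigma^k\log\sigma+b,
\end{equation}
where $a,b$ are smooth and depend smoothly on $g$.

The two-point function $\Lambda$ is \emph{Hadamard} if $\Lambda-H^k_g\in C^k$ near the diagonal for all $k$. By \cite{Ra} this is equivalent to the wave front set condition used in \cite{GW}. In particular $\Lambda$ is then smooth at spacelike separation. The expectation values of quadratic Wick polynomials, among them $\langle T\rangle_\Lambda$, are given by derivatives of $\Lambda-H_g^k$ on the diagonal plus local curvature terms. The tensor $\langle T\rangle_\Lambda$ is smooth and conserved. See \cite{KW,Mo} for these facts.

\subsection{Cauchy data and smoothing kernels}\label{ss:kernels}
The Cauchy data of $u$ are ${\bf u}=(u,\p_\tau u)$. On $[0,\infty)\times\Sigma$ the equation $Pu=0$ reads $\p_\tau{\bf u}=\cA(\tau){\bf u}$, where $\cA$ is a matrix of differential operators. Since the boundary is a spacelike future boundary, no boundary condition is needed. We obtain an evolution $\cU(\tau,s)$, $\tau\geq s$, on
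\[
\cH^j=H^{j+1}(\Sigma)\oplus H^j(\Sigma),\quad j\in\mathbb N.
\]
For $g=g_0$ we write $\cA_0$ and $\cU_0(\tau-s)$.

The Cauchy data $C_\Lambda(\tau)$ of a bi-solution $\Lambda$ are the $2\times2$ matrix of distributions $\p_\tau^a\p_{\tau'}^b\Lambda|_{\tau'=\tau}$, $a,b\in\{0,1\}$. For a kernel $X$ and an operator $D$, we write $DX$ and $XD^\top$ for the action of $D$ in the first and in the second variable. Thus
\[
\p_\tau C_\Lambda=\cA C_\Lambda+C_\Lambda\cA^\top.
\]
The operator $\cU^\top$ preserves test functions supported in $\Sigma^\circ$. Hence solutions of this equation are unique in the class of distributions.

Let $\cW^j$, resp.\ $\cK^j$, be the space of kernels of bounded, resp.\ compact operators from $(\cH^j)'$ to $\cH^j$. Let $\cW=\bigcap_j\cW^j$ and $\cK=\bigcap_j\cK^j$. We use the same notation on $\Sigma_{\rm c}$. We will often use three elementary facts:
\begin{itemize}
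\item[-] if $X\in\cW^{j+1}$ and $\psi\in\coinf(\Sigma)$, then $\psi X,\,X\psi\in\cK^j$;
\item[-] a compactly supported kernel of class $C^l$ belongs to $\cK^j$ if $l$ is large;
\item[-] the norm of $\cW^j$ controls the supremum of any given derivative of the kernel if $j$ is large.
\end{itemize}
Here functions in $\coinf(\Sigma)$ need not vanish on $\p\Sigma$.

We fix a cutoff $\varphi$ on $\Sigma\times\Sigma$, equal to $1$ near the diagonal and supported very close to it. We denote by $\sH^k_g(\tau)$ the product of $\varphi$ with the Cauchy data of $H^k_g$.

On a cap, let $C_{\rm c}$ and $C_{{\rm c},\beta}$ be the Cauchy data of the ground state and of the $\beta$-KMS state. Their difference is
\begin{equation}\label{Theta}
\Theta=C_{{\rm c},\beta}-C_{\rm c}=\begin{pmatrix}\epsilon_{\rm c}^{-1}n_\beta(\epsilon_{\rm c})&0\\0&\epsilon_{\rm c}\,n_\beta(\epsilon_{\rm c})\end{pmatrix}.
\end{equation}
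It belongs to $\cW$ by \eqref{gap} and elliptic regularity.

\subsection{The Hartle-Hawking-Israel state}
By $({\rm hor})$ the Riemannian metric $N^2d\vartheta^2+h$, $\vartheta\in\rr/\beta\mathbb Z$, extends smoothly across $B$. This gives a manifold $M_{\rm E}$ of bounded geometry, which contains $\Sigma_{\rm K}=\{\vartheta=0\}\cup B\cup\{\vartheta=\beta/2\}$. Let $G_{\rm E}=(-\Delta+m^2)^{-1}$ on $M_{\rm E}$.

\begin{theorem}[\cite{Sa}, see also \cite{Ge}]\label{HHI}
There is a $\phi_s$-invariant Hadamard two-point function $\Lambda_{\rm H}$ on $M_{\rm K}$ whose restriction to $M_{\rm I}$ is the $\beta$-KMS state:
\begin{equation}\label{KMS}
\Lambda_{\rm H}(f,f)=\Big(\alpha_f\Big|\,\epsilon^{-1}\big(\tfrac12+n_\beta(\epsilon)\big)\alpha_f\Big),\quad f\in\coinf(M_{\rm I})\hbox{ real}.
\end{equation}
Up to constant factors, its Cauchy data on $\Sigma_{\rm K}$ are the one-sided boundary values of the kernel of $G_{\rm E}$ and of its normal derivatives.
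\end{theorem}

The data $C_{{\rm c},\beta}$ are obtained in the same way from the Green operator $G_{{\rm E},{\rm c}}$ of $(\rr/\beta\mathbb Z)\times\Sigma_{\rm c}$. We write $C_{\rm H}$ for the Cauchy data of $\Lambda_{\rm H}$ on $\Sigma$. They do not depend on $\tau$.

\begin{proposition}\label{HHfar}
\begin{enumerate}
\item If $\chi_1\prec\chi_2$ are end cutoffs, then $\chi_1(C_{\rm H}-C_{{\rm c},\beta}\chi_2)\in\cK$.
\item Let $\psi\in\coinf(\Sigma)$ and $Q=C_{\rm H}-\sH^k_{g_0}$. Then $\psi Q,\,Q\psi\in\cW^j$ if $k$ is large enough.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\chi_1,\chi_2$ as functions independent of $\vartheta$. Then
\[
\chi_1G_{\rm E}-\chi_1G_{{\rm E},{\rm c}}\chi_2=\chi_1G_{{\rm E},{\rm c}}[-\Delta,\chi_2]G_{\rm E}.
\]
The coefficients of $[-\Delta,\chi_2]$ have compact support, disjoint from $\supp\chi_1$. By elliptic regularity the right hand side is compact from $H^{-l}$ to $H^l$ for all $l$. The same is then true of its traces on $\Sigma_{\rm K}$.

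It remains to pass from $\Sigma_{\rm K}$ to $\Sigma$. The map $\Gamma$ which sends Cauchy data on $\Sigma_{\rm K}$ to Cauchy data on $\Sigma$ is bounded in all Sobolev norms. Both surfaces are acausal and they coincide on the support of an end cutoff $\chi$. Hence $\chi\Gamma=\Gamma\chi=\chi$, with $\chi$ placed on the slice $\vartheta=0$. Moreover $\Gamma$ involves only a compact part of the slice $\vartheta=\beta/2$. The kernel of $G_{{\rm E},{\rm c}}$ between the two slices is smoothing, so its contribution is compact. This proves (1).

For (2), choose $\chi_2$ with support far from $\supp\psi$. Then $\chi_1Q\psi\in\cK$ by (1). The kernel $(1-\chi_1)Q\psi$ has compact support, and it is as regular as we like by the Hadamard property. The same argument applies to $\psi Q$, because $C_{\rm H}$ is hermitian.
\end{proof}

\section{Spectral and scattering theory in the exterior}\label{s3}

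\subsection{Normal form near the horizon}
The metric $N^{-2}h$ is conformally compact at $B$, and $|dN|_h=\kappa$ on $B$. By \cite{GL} it can be written near $B$ as
\[
dr^2+(\kappa\varrho)^{-2}\tilde\gamma(\varrho),\quad \varrho=\e^{-\kappa r},
\]
with $\tilde\gamma$ smooth up to $\varrho=0$. The operator $A-m^2N^2$ is the Laplacian of this metric with respect to the measure $N^{-1}\dvol_h=J\,dr\,dy$. The function $J>0$ is smooth in $(\varrho,y)$ up to $\varrho=0$. After conjugation by $J^{1/2}$ we obtain, for $r$ large,
\begin{equation}\label{normal}
A=-\p_r^2+L(r)+W(r),\qquad L\geq0,\quad L'\leq-\kappa L,\quad\|W(r)\|\leq C\e^{-\kappa r}.
\end{equation}
Here $L(r)$ is the operator on $L^2(B,dy)$ with quadratic form $\kappa^2\varrho^2\int_B|\nabla_yu|_{\tilde\gamma}^2dy$, and $W$ is a real function.

Let $E>0$ and $(A-E)u=f$. Using norms in $L^2(B)$, we set
\[
\Phi[u](r)=\|u'\|^2+E\|u\|^2-(u|Lu).
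\]
Then $\Phi'=2\re(u'|Wu-f)-(u|L'u)$. Let $\eta=C_E\e^{-\kappa r}$, with $C_E$ so large that $2\|W\|\|u'\|\|u\|\leq\eta(\|u'\|^2+E\|u\|^2)$. If $r_0$ is large, we get
\begin{equation}\label{mono}
\Phi'+\eta\Phi\geq\tfrac\kappa2(u|Lu)-2\|u'\|\|f\|,\quad r\geq r_0.
\end{equation}
Since $\eta$ is integrable, the integrating factor $\exp\int_{r_0}^r\eta$ is bounded.

\begin{lemma}\label{rellich}
Let $E>0$ and let $u\in C^\infty(\Sigma_+)$ solve $Au=Eu$. If $u$ is square integrable near $B$ for the measure $N^{-1}\dvol_h$, then $u=0$.
\end{lemma}

This is a Rellich type theorem, cf.\ \cite{Ma}. A proof by Kato's method \cite{Ka} is given in Appendix~\ref{a1}.

\subsection{Absolute continuity}\label{ss:ac}
Let $x\in\fh$ have a spectral measure $\mu$ for $A$ which is supported in a compact subset of $(0,\infty)$. By elliptic regularity, the map $L^2(\mu)\ni F\mapsto F(A)x\in H^l(\Omega)$ is Hilbert-Schmidt for all $l$ and all $\Omega\Subset\Sigma_+$. It has therefore a kernel:
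\begin{equation}\label{gef}
F(A)x=\int F(E)\,u_E\,d\mu(E),\qquad u_E\in C^\infty(\Sigma_+),\quad Au_E=Eu_E.
\end{equation}
Since $F\mapsto F(A)x$ is an isometry into $\fh$, we have $u_E\neq0$ for $\mu$-a.e.\ $E$.

\begin{proposition}\label{ac}
The spectrum of $A$ is purely absolutely continuous.
\end{proposition}

\begin{proof}
By \eqref{gap} the kernel of $A$ is trivial. So if the claim fails, there is $x\neq0$ as above with $\mu$ singular. For an interval $I$ centered at $E$, set $u_I=\mu(I)^{-1}1_I(A)x$. By the Lebesgue-Besicovitch differentiation theorem, for $\mu$-a.e.\ $E$ we have
\[
u_I\to u_E\hbox{ in }C^\infty(\Sigma_+),\qquad |I|/\mu(I)\to0,\qquad\hbox{as }|I|\to0.
\]
Fix such an $E$ with $u_E\neq0$, and let $f_I=(A-E)u_I$. We have $\|u_I\|_\fh^2=\mu(I)^{-1}$ and $\|f_I\|_\fh\leq|I|\,\|u_I\|_\fh$. Also $(u_I|Au_I)\leq C\|u_I\|^2_\fh$. Hence $\Phi[u_I]$ is integrable on $[r_0,\infty)$, and
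\[
\int_{r_0}^\infty\|u_I'\|\,\|f_I\|\,dr\leq C\,|I|/\mu(I)\to0.
\]
We integrate \eqref{mono} from $r$ to infinity, along a sequence on which $\Phi[u_I]$ tends to $0$. Then we let $|I|\to0$ and use Fatou's lemma. This gives
\[
\Phi[u_E](r)+\frac\kappa2\int_r^\infty(u_E|Lu_E)\,dr'\leq0,\quad r\geq r_0.
\]
Thus $(u_E|Lu_E)$ is integrable. Also $\Phi[u_E]\leq0$, so $E\|u_E\|^2\leq(u_E|Lu_E)$. Hence $u_E$ is square integrable near $B$, which contradicts Lemma~\ref{rellich}.
\end{proof}

\subsection{Waves coming from infinity}
We use Pearson's theorem together with the invariance principle \cite[Sect.~6.2]{Ya}. Let $H_1,H_2$ be selfadjoint, $J$ bounded and $H_2J-JH_1$ of trace class. Let $F$ be smooth with $F'\neq0$ on an open interval which carries both spectral measures. Then the strong limits of $\e^{\ii sF(H_2)}J\e^{-\ii sF(H_1)}$ as $s\to\pm\infty$ exist on the absolutely continuous subspace of $H_1$.

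\begin{proposition}\label{proj}
Let $\chi$ be an end cutoff.
\begin{enumerate}
\item The limit $\Pi$ in \eqref{Pi} exists. It is an orthogonal projection which commutes with $\epsilon$ and does not depend on $\chi$.
\item If $F$ is continuous on $[0,\infty)$ and tends to $0$ at infinity, then
\[
\slim_{s\to+\infty}\e^{-\ii s\epsilon}\chi F(A_{\rm c})\chi\,\e^{\ii s\epsilon}=F(A)\Pi.
\]
In particular $\Pi=1_{[m_0,\infty)}(\epsilon)\Pi$.
\item $\Pi\neq0$ if the black hole is asymptotically flat.
\end{enumerate}
\end{proposition}

\begin{proof}
The commutator $[A,\chi]$ is of first order with compactly supported coefficients. Hence $[A,\chi](A+1)^{-3}$ is of trace class, and so is
\[
[(A+1)^{-5},\chi]=-\sum_{i=1}^5(A+1)^{-i}[A,\chi](A+1)^{i-6}.
\]
By Prop.~\ref{ac} and Pearson's theorem, $\Pi$ exists and commutes with $\epsilon$. For $\psi\in\coinf(\Sigma_+)$ the operator $\psi(A+1)^{-1}$ is compact, so $\psi\e^{\ii s\epsilon}\to0$ strongly. We apply this to $\chi^2-\chi$ and to the difference of two cutoffs, and obtain (1).

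The operator $F(A_{\rm c})\chi-\chi F(A)$ is compact for $F(E)=(E+1)^{-1}$ by the resolvent identity. By the Stone-Weierstrass theorem it is compact for all $F$ as in (2). This gives the limit in (2). The last claim follows by taking $F$ supported below $m_0^2$.

The argument used for (1) also shows that $\e^{-\ii s\epsilon}\chi\,\e^{\ii s\epsilon_{\rm c}}$ has a strong limit on the absolutely continuous subspace of $A_{\rm c}$. As $1-\chi$ has compact support in $\Sigma_{\rm c}$, this limit is an isometry into $\Ran\Pi$. In the asymptotically flat case $A_{\rm c}$ is a long range perturbation of $-\Delta+m^2$ near infinity. Its absolutely continuous subspace is then non-trivial, see e.g.\ \cite[Ch.~XXX]{Ho}.
\end{proof}

For real $f\in\coinf(M_{\rm I})$ set $f_s=f\circ\phi_{-s}$, so that $\alpha_{f_s}=\e^{\ii s\epsilon}\alpha_f$. If $u$ is a smooth solution on $M_{\rm I}$ with data $(u_0,u_1)$ at $t=0$, then
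\begin{equation}\label{pair}
\int f_su\,\dvol_{g_0}=(a_s|u_0)+(b_s|u_1),\quad a_s=\re(\e^{\ii s\epsilon}\alpha_f),\quad b_s=\im(\e^{\ii s\epsilon}\epsilon^{-1}\alpha_f).
\end{equation}
By finite speed of propagation, $a_s$ and $b_s$ have compact support in $\Sigma_+$.

\section{Classical solutions across the horizon}\label{s4}

\subsection{Boundedness and a Liouville lemma}

\begin{proposition}\label{bounded}
Assume $({\rm out})$. Then $\sup_{\tau\geq s\geq0}\|\cU(\tau,s)\|_{B(\cH^j)}<\infty$ for all $j\in\mathbb N$.
\end{proposition}

For $g=g_0$ this is the red-shift argument of \cite{DR}. The proof under $({\rm out})$ is given in Appendix~\ref{a2}. In the rest of this section $g=g_0$.

\begin{lemma}\label{liouville}
Let $u$ be a smooth solution of $Pu=0$ on $\rr\times\Sigma$ which is bounded with all derivatives. If $u=0$ on $M_{\rm I}$, then $u=0$.
\end{lemma}

\begin{proof}
All derivatives of $u$ in $(v,\rho,y)$ are $O(|\rho|^l)$ for every $l$, uniformly in $v$. In the coordinates $(U,V,y)$ we have $\p_U=V\p_\rho$ and $\p_V=(\kappa V)^{-1}\p_v+U\p_\rho$. So for bounded $U,V$, each derivative of $u$ in these coordinates is $O(|UV|^lV^{-l_0})$ for all $l$, where $l_0$ is its order. Therefore $u$ extends by zero across $V=0$ to a smooth solution on $M_{\rm K}\cap\{\rho\geq-\rho_1\}$. The extension has zero Cauchy data on $\Sigma_{\rm K}$, so it vanishes.
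\end{proof}

\subsection{Local decay}

\begin{proposition}\label{decay}
Let $\psi\in\coinf(\Sigma)$. Then $\psi\,\cU_0(\tau)\to0$ strongly on $\cH^j$ as $\tau\to+\infty$.
\end{proposition}

\begin{proof}
By Prop.~\ref{bounded} it suffices to consider a solution $u$ with smooth, compactly supported data. Let $\theta(\tau)$ increase from $0$ to $1$ inside $(0,1)$. Let $\zeta(\rho)$ equal $1$ for $\rho\geq0$ and $0$ near $-\rho_1$. Then $\tilde u=G(\zeta[P,\theta]u)$ is a smooth solution on $M_{\rm K}$, and it equals $u$ on $M_{\rm I}\cap\{\tau\geq1\}$.

The data $(u_0,u_1)=(\tilde u,\p_t\tilde u)$ on $\Sigma_+$ are smooth up to $B$ and vanish near infinity. We have $u_1=O(N)$, so $u_1\in\fh$. Using a logarithmic cutoff at $B$, we see that $u_0$ is a limit of functions in $\coinf(\Sigma_+)$ for the norm
\[
\Big(\int N\big(|\nabla u_0|^2+m^2|u_0|^2\big)\dvol_h\Big)^{1/2}.
\]
On $\coinf(\Sigma_+)$ this norm equals $\|\epsilon u_0\|_\fh$. In \eqref{pair}, the vectors $\epsilon^{-1}a_s$ and $b_s$ are bounded in $\fh$, and they tend weakly to $0$ by Prop.~\ref{ac}. Hence $\phi_s^*u\to0$ in $\mathcal D'(M_{\rm I})$.

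By Prop.~\ref{bounded}, $u$ is bounded with all derivatives for $\tau\geq0$. So every sequence $s\to+\infty$ has a subsequence along which $\phi_s^*u$ converges in $C^\infty(\rr\times\Sigma)$. The limit is a solution, it is bounded with all derivatives, and it vanishes on $M_{\rm I}$. By Lemma~\ref{liouville} it is zero.
\end{proof}

\section{The Unruh state and the Hawking effect}\label{s5}

\subsection{The incoming thermal bath}
Fix a cap and an end cutoff $\chi$. With $\Theta$ as in \eqref{Theta}, let
\[
Z=\chi\Theta\chi\in\cW.
\]
Let $w$ be the bi-solution for $g_0$ with Cauchy data $Z$ at $\tau=0$. It is smooth, real, symmetric and positive.

\begin{proposition}\label{bath}
As $s\to+\infty$, $\phi_s^*w$ converges in $C^\infty((\rr\times\Sigma)^2)$. The limit $w_\infty$ is a positive, $\phi_s$-invariant bi-solution, and for real $f\in\coinf(M_{\rm I})$
\begin{equation}\label{winf}
w_\infty(f,f)=\big(\alpha_f\big|\,\epsilon^{-1}n_\beta(\epsilon)\Pi\,\alpha_f\big).
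\end{equation}
The limit does not depend on the cap, on $\chi$ or on $\tau$. It extends smoothly to $M_0\times M_0$.
\end{proposition}

\begin{proof}
We first work in the exterior. Choose a continuous function $F$ on $[0,\infty)$ with $F(\lambda^2)=\lambda^{-1}n_\beta(\lambda)$ for $\lambda\geq m_0$. The data $Z$ are supported where $\tau=t$, so by \eqref{pair}
\[
w(f_s,f_s)=(a_s|\chi F(A_{\rm c})\chi a_s)+(b_s|\chi A_{\rm c}F(A_{\rm c})\chi b_s).
\]
Let $D$ be a bounded, real, selfadjoint operator such that $\e^{-\ii s\epsilon}D\e^{\ii s\epsilon}\to D_\infty$ strongly, and let $x_s=\e^{\ii s\epsilon}x$. By Prop.~\ref{ac},
\[
(\bar x_s|Dx_s)=\big(\bar x\big|\e^{2\ii s\epsilon}\,\e^{-\ii s\epsilon}D\e^{\ii s\epsilon}x\big)\to0.
\]
Hence both $(\re x_s|D\re x_s)$ and $(\im x_s|D\im x_s)$ tend to $\frac12(x|D_\infty x)$. We apply this with $x=\alpha_f$ and with $x=\epsilon^{-1}\alpha_f$. By Prop.~\ref{proj} (2), $w(f_s,f_s)$ tends to $(\alpha_f|F(A)\Pi\alpha_f)$, which is the right hand side of \eqref{winf}.

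Next, the data of $w$ at times $\tau,\tau'\geq0$ are $\cU_0(\tau)Z\,\cU_0(\tau')^\top$. By Prop.~\ref{bounded} they are bounded in every $\cW^j$, so $w$ is bounded with all derivatives. Hence $\phi_s^*w$ has limit points in $C^\infty$ along every sequence $s\to+\infty$. They are bi-solutions, bounded with all derivatives, and they all satisfy \eqref{winf}.

The difference of two such bi-solutions vanishes on $M_{\rm I}\times M_{\rm I}$. Applying Lemma~\ref{liouville} in the first variable and then in the second, we see that it vanishes everywhere. This proves convergence, and also independence of all choices. As $\rho_1<\rho_*$ is arbitrary, $w_\infty$ is defined on $M_0\times M_0$.
\end{proof}

\begin{definition}\label{defU}
We set $\Lambda_{\rm U}=\Lambda_{\rm H}-w_\infty$ on $M_0\times M_0$.
\end{definition}

Then $\Lambda_{\rm U}$ is an invariant bi-solution with the same singularities and the same antisymmetric part as $\Lambda_{\rm H}$. It satisfies \eqref{unruh} by \eqref{KMS} and \eqref{winf}. Its positivity across the horizon is proved in Subsect.~\ref{ss:end}.

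\subsection{States which are vacua at spatial infinity}

\begin{definition}\label{vac}
A Hadamard two-point function $\Lambda$ on a collapse spacetime is a \emph{vacuum at spatial infinity} if, for some cap and some end cutoffs $\chi_1\prec\chi_2$,
\[
\chi_1\big(C_\Lambda(0)-C_{\rm c}\chi_2\big)\in\cK.
\]
\end{definition}

Apart from the Hadamard condition, this imposes nothing in bounded regions. It is also unaffected by adding any element of $\cK$ to $C_\Lambda(0)$.

\begin{theorem}\label{conv}
The conclusions of Thm.~\ref{main2} hold for every Hadamard two-point function $\Lambda$ which is a vacuum at spatial infinity.
\end{theorem}

\begin{proof}
Fix $j$ and let $k$ be large compared with $j$. We define $Z$ using the cap of Def.~\ref{vac} and $\chi=\chi_2$. With $Q=C_{\rm H}-\sH_{g_0}^k$, we set
\[
Y(\tau)=C_\Lambda(\tau)-\sH^k_g(\tau)-Q.
\]

\emph{Step 1: $Y(0)+Z\in\cK^j$.} Let $X=Y(0)+Z$. If $\varphi$ is supported close enough to the diagonal, then $\sH^k_g-\sH^k_{g_0}$ vanishes when one of its arguments lies in $\supp\chi_1$. By Def.~\ref{vac}, Prop.~\ref{HHfar} (1) and \eqref{Theta},
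\[
\chi_1X\in\chi_1(C_{\rm c}-C_{{\rm c},\beta}+\Theta)\chi_2+\cK=\cK.
\]
The kernels $C_\Lambda$, $C_{\rm H}$ and $Z$ are hermitian, so also $X\chi_1\in\cK$. The remaining piece $(1-\chi_1)X(1-\chi_1)$ has compact support. For $k$ large it is as regular as we like, because $\Lambda$ and $\Lambda_{\rm H}$ are Hadamard and $\Sigma$ is acausal.

\emph{Step 2: the equation for $Y$.} Let
\[
R_g(\tau)=\cA\sH_g^k+\sH_g^k\cA^\top-\p_\tau\sH_g^k.
\]
This kernel consists of two kinds of terms. The first are commutators with $\varphi$. They are supported away from the diagonal, where $\sigma>0$. The second are the equal time values of \eqref{PH} and of its first time derivatives. On a spacelike slice $\sigma$ is comparable to the squared distance, and it vanishes to second order on the diagonal for every metric. So for any given $l$, if $k$ is large, both kinds of terms are of class $C^l$ and are Lipschitz functions of $g$ with values in $C^l$. By $({\rm out})$, $R_g(\tau)-R_{g_0}$ has fixed compact support, and it is $O(\langle\tau\rangle^{-1-\delta})$ in $C^l$.

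Invariance of $\Lambda_{\rm H}$ gives $\cA_0Q+Q\cA_0^\top=-R_{g_0}$. Setting $\cA_1=\cA-\cA_0$, we obtain
\begin{equation}\label{eqY}
\p_\tau Y=\cA Y+Y\cA^\top+S,\qquad S=\cA_1Q+Q\cA_1^\top+R_g-R_{g_0}.
\end{equation}
The coefficients of $\cA_1$ have fixed compact support, and its norm from $\cH^{i+1}$ to $\cH^i$ is $O(\langle\tau\rangle^{-1-\delta})$ for all $i$. By Prop.~\ref{HHfar} (2), $S\in L^1([0,\infty);\cK^j)$. Duhamel's formula and Prop.~\ref{bounded} now show that $Y(\tau)$ is bounded in $\cW^j$.

\emph{Step 3: the limit.} We rewrite \eqref{eqY} with $\cA_0$ in place of $\cA$. The source becomes $\tilde S=S+\cA_1Y+Y\cA_1^\top$, which lies in $L^1([0,\infty);\cK^{j-2})$ by Step 2. Thus
\[
Y(\tau)+\cU_0(\tau)Z\,\cU_0(\tau)^\top=\cU_0(\tau)X\,\cU_0(\tau)^\top+\int_0^\tau\cU_0(\tau-s)\tilde S(s)\,\cU_0(\tau-s)^\top ds.
\]
Let $\psi\in\coinf(\Sigma)$. By Prop.~\ref{decay}, the product of $\psi\,\cU_0(\tau)$ with a compact operator tends to $0$ in norm. By dominated convergence, $\psi$ times the right hand side tends to $0$ in $\cW^{j-2}$. The second term on the left converges to the Cauchy data of $w_\infty$ by Prop.~\ref{bath}. We conclude that for each $l$, if $k$ is large,
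\begin{equation}\label{limit}
C_\Lambda(\tau)-\sH^k_g(\tau)\to C_{\Lambda_{\rm U}}-\sH^k_{g_0}\quad\hbox{in }C^l_{\rm loc}(\Sigma\times\Sigma)\hbox{ as }\tau\to+\infty.
\end{equation}

\emph{Step 4: conclusion.} Using the equation and \eqref{PH}, every derivative of $\Lambda-H^k_g$ on the diagonal can be expressed in terms of spatial derivatives of its Cauchy data and of the metric. Since $\phi_s^*g\to g_0$ in $C^\infty$, \eqref{limit} implies that all quadratic Wick polynomials converge with all derivatives.

Also $\sH_g^k(\tau)\to\sH^k_{g_0}$ as distributions, so $C_\Lambda(\tau)\to C_{\Lambda_{\rm U}}$ as distributions. Let $f,f'\in\coinf(\rr\times\Sigma^\circ)$ be supported in $\tau>\tau_0$. Solving the equation backwards, we write $\Lambda(f_s,f'_s)$ as the pairing of $C_\Lambda(\tau_0+s)$ with test functions on $\Sigma^\circ$. As $s\to+\infty$ these test functions converge in $\coinf(\Sigma^\circ)$ to those obtained for $g_0$. Hence $\Lambda(f_s,f_s')\to\Lambda_{\rm U}(f,f')$.
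\end{proof}

\subsection{The \emph{in} state}

\begin{proposition}\label{in}
On a collapse spacetime the \emph{in} state exists and is Hadamard. It is a vacuum at spatial infinity.
\end{proposition}

\begin{proof}
We take as cap the static star $(\hat\Sigma,h_{\rm in},c_{\rm in})$. On $t\leq0$ the shift vector has compact support, so we can remove it by a diffeomorphism which is the identity at $t=0$ and near infinity. We may also modify the metric for $t>0$ so that it is static for large $t$.

We can then apply \cite[Thm.~5.5]{GW}. The positivity hypothesis of that theorem is used only to ensure that the asymptotic spatial operator is bounded below by a positive constant, which holds here by \eqref{gap}. Let $\hat\cU$ be the Cauchy evolution on $\hat\Sigma$. The theorem states that the \emph{in} state exists and is Hadamard, and that its Cauchy data $C_{\rm in}$ at $t=0$ have two properties.

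(a) $C_{\rm in}=\lim_{t\to-\infty}\hat\cU(0,t)C_{\rm c}\,\hat\cU(0,t)^\top$ in the norm of operators from the dual of $H^{1/2}\oplus H^{-1/2}$ to that space.

(b) $C_{\rm in}-C_{\rm ref}\in\cW$. Here $C_{\rm ref}$ is a matrix of uniform pseudodifferential operators, built from a solution $b(t)$ of an operator Riccati equation modulo smoothing terms \cite[Sect.~4]{GW}.

The Riccati equation determines the full symbol of $b(t)$ recursively and locally from the metric. For the static star it is solved by the square root of the spatial operator, and the resulting state is the ground state. The two metrics agree near the support of an end cutoff, so $C_{\rm ref}$ and $C_{\rm c}$ have the same full symbol there. By (b) and pseudolocality,
\[
X:=\chi_1(C_{\rm in}-C_{\rm c}\chi_2)\in\cW.
\]

It remains to show that $X$ is compact. Let $\chi^{(R)}$ be end cutoffs, bounded with all derivatives uniformly in $R$, whose supports tend to infinity as $R\to\infty$. Fix $t$. For $R$ large, finite speed of propagation shows that $\chi^{(R)}\hat\cU(0,t)$ is unchanged if $\hat\cU$ is replaced by the static evolution, which preserves $C_{\rm c}$. Hence
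\[
\chi^{(R)}\big(\hat\cU(0,t)C_{\rm c}\,\hat\cU(0,t)^\top-C_{\rm c}\big)\chi^{(R)}=0.
\]
So $\chi^{(R)}X\chi^{(R)}\to0$ in the norm of (a). This family is bounded in every $\cW^j$, so by interpolation it tends to $0$ in every $\cW^j$. Since $X-\chi^{(R)}X\chi^{(R)}\in\cK$, we obtain $X\in\cK$. Restricting to $\Sigma$ gives the claim.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:end}

\begin{proof}[Proof of Thm.~\ref{main2}]
Combine Prop.~\ref{in} with Thm.~\ref{conv}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main1}]
Part (1) follows from Props.~\ref{ac} and \ref{proj}.

For (2), only the positivity of $\Lambda_{\rm U}$ remains to be shown. We fill in $\p\Sigma$ by a compact manifold and obtain $\hat\Sigma$. We extend the lapse, the shift and the spatial metric of $g_0$ to $\rr\times\hat\Sigma$. We keep them unchanged near $[0,\infty)\times\Sigma$ and near infinity, make them time independent for $t\geq0$, and make the metric static for $t\leq-1$. The slices are complete and all coefficients are uniformly bounded, so the result is globally hyperbolic. It is thus a collapse spacetime. By Thm.~\ref{main2}, $\Lambda_{\rm U}$ is a limit of positive bi-distributions on $\rr\times\Sigma^\circ$. Since $\rho_1<\rho_*$ is arbitrary, $\Lambda_{\rm U}$ is positive on $M_0$.

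We turn to (3). The energy current $-\langle T\rangle_{\Lambda_{\rm U}}(\xi,\cdot)$ is conserved and stationary. Its outward flux $\mathcal L$ per unit Killing time is therefore the same through all stationary surfaces that enclose the horizon. On the horizon it equals $-\int_B\langle T\rangle_{\Lambda_{\rm U}}(\xi,\xi)\,\dvol_{\gamma(0)}$.

The function $\langle T\rangle_{\Lambda_{\rm H}}(\xi,\xi)$ is continuous and invariant on $M_{\rm K}$, and it vanishes at $U=V=0$. So it vanishes on the horizon. As $\xi$ is null there, we obtain
\begin{equation}\label{flux}
\mathcal L=\int_Bq|_{\rho=0}\,\dvol_{\gamma(0)},\qquad q(z)=\big((\xi\otimes\xi)w_\infty\big)(z,z).
\end{equation}
The function $q$ is smooth and stationary, and $q\geq0$ because $w_\infty$ is positive. Hence $\mathcal L\geq0$.

Suppose that $\mathcal L=0$. Then $q=O(\rho)$. Let $\Omega$ be a collar of $B$ in $\Sigma_+$. There $N^{-1}\dvol_h$ is comparable to $\rho^{-1}d\rho\,dy$, so \eqref{winf} gives
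\[
\big\|1_\Omega\,(\epsilon\,n_\beta(\epsilon))^{1/2}\,\Pi\big\|^2_{\rm HS}=\int_\Omega q\,N^{-1}\dvol_h<\infty.
\]
Let $x\in\Ran\Pi$ have compact spectral support in $(0,\infty)$. Then the map $F\mapsto1_\Omega F(A)x$ is Hilbert-Schmidt on $L^2(\mu)$. So the functions $u_E$ in \eqref{gef} are square integrable on $\Omega$ for $\mu$-a.e.\ $E$. By Lemma~\ref{rellich} they vanish, and $x=0$. Thus $\mathcal L=0$ implies $\Pi=0$. The last assertion follows from Prop.~\ref{proj} (3).
\end{proof}

On the Schwarzschild spacetime the range of $\Pi$ is described by the scattering theory of \cite{Ba1}. Separation of variables then turns \eqref{flux} into Hawking's formula
\[
\mathcal L=\frac1{2\pi}\sum_{\ell\geq0}(2\ell+1)\int_m^\infty\frac{\omega\,\Gamma_\ell(\omega)}{\e^{\beta\omega}-1}\,d\omega,
\]
where $\Gamma_\ell$ is the transmission probability. This standard computation is not used above.

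\appendix
\section{}\label{app}

\subsection{Proof of Lemma~\ref{rellich}}\label{a1}
We use the normal form \eqref{normal} and write $\Phi=\Phi[u]$.

We first show that $\Phi\leq0$ on $[r_0,\infty)$. Otherwise \eqref{mono} gives $\Phi\geq c>0$ for all large $r$. Then $\|u'\|^2\geq c-E\|u\|^2$, and hence
\[
(\|u\|^2)''=2\|u'\|^2+2(u|(L+W-E)u)\geq2c-C\|u\|^2.
\]
Integrating this against translates of a fixed bump function contradicts the integrability of $\|u\|^2$.

For $p\geq0$ let $v=r^pu$, $\lambda=\sqrt E$ and
\[
\Phi_p=\|v'\|^2+\Big(E+\frac{p(p+1)}{r^2}-\frac\lambda r\Big)\|v\|^2-(v|Lv).
\]
From $v''=\frac{2p}rv'-\frac{p(p+1)}{r^2}v+(L+W-E)v$ we obtain
\begin{align*}
(r^2\Phi_p)'={}&(4p+2)r\|v'\|^2+(2Er-\lambda)\|v\|^2\\
&+2\re\big(v'\big|(r^2W-\lambda r)v\big)-\big(v\big|(r^2L'+2rL)v\big).
\end{align*}
By \eqref{normal} this is non-negative for $r\geq r_0$, after increasing $r_0$ independently of $p$. On the other hand
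\[
r^{-2p}\Phi_p=\Phi+\frac pr(\|u\|^2)'+\Big(\frac{2p^2+p}{r^2}-\frac\lambda r\Big)\|u\|^2.
\]
Suppose that $u(r_1)\neq0$ for some $r_1\geq r_0$. Then $\Phi_p(r_1)>0$ for some large $p$, and so $\Phi_p>0$ on $[r_1,\infty)$. Since $\|u\|^2$ is integrable, there are arbitrarily large $r$ with $(\|u\|^2)'\leq0$. At such a point $\Phi>0$, which is a contradiction.

Thus $u=0$ near $B$. By unique continuation $u=0$ on the connected manifold $\Sigma_+$. \qed

\subsection{Proof of Prop.~\ref{bounded}}\label{a2}
Estimates on bounded time intervals are standard, so we may assume that $s$ is large, depending on $j$. Let $u$ be a real smooth solution with spatially compact support. We set $e(\tau)=\langle\tau\rangle^{-1-\delta}$. For a region $O$, let $E_j(\tau;O)$ be the sum of the squared $L^2$ norms, on the part of the slice at time $\tau$ which lies in $O$, of all derivatives of $u$ of order at most $j+1$. By the equation, $E_j(\tau)=E_j(\tau;\Sigma)$ is comparable to $\|{\bf u}(\tau)\|^2_{\cH^j}$.

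Let $T[u]$ be the classical stress-energy tensor. For a vector field $X$ we have
\begin{equation}\label{div}
{\rm div}\big(T[u](X,\cdot)\big)=K^X[u]-(Pu)Xu,\qquad K^X[u]=T[u]\cdot\nabla X.
\end{equation}
The \emph{$X$-energy} is the flux of this current through a slice. If $X$ is future timelike, the energy is positive and the flux through a spacelike future boundary has the favorable sign.

\smallskip
\emph{Step 1: Killing energies.} Let $D=\{\rho\geq-C_0e(\tau)\}$. By \eqref{ginv} and $({\rm out})$, if $C_0$ and $\tau$ are large then $\p D$ is a spacelike future boundary for $g$. Let ${\bf n}$ be the future unit normal to the slices for $g_0$. If $C_1\gg C_0$ and $\tau$ is large, then $X=\xi+C_1e(\tau){\bf n}$ is future timelike on $D$.

The deformation tensor of $X$ is $O(e)$. Also $P\xi^iu=[P,\xi^i]u$ is $O(e)$ times derivatives of $u$ of order at most $i+1$. Let $I_j(\tau)$ be the sum of the $X$-energies in $D$ of $\xi^iu$, $i\leq j$. By \eqref{div},
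\begin{equation}\label{e1}
I_j(\tau)\leq CE_j(s)+C\int_s^\tau e(\tau')E_j(\tau';D)\,d\tau'.
\end{equation}
Fix $\rho'>0$. For $\tau$ large, $\xi$ is uniformly timelike on $\rho\geq\rho'/2$. There $I_j$ controls $\xi^iu$ in $H^1$ and $\xi^{i+1}u$ in $L^2$ for $i\leq j$, since $m>0$. Moreover $P$ is uniformly elliptic on the slices there, modulo terms that contain $\xi$. Elliptic estimates and induction on the number of spatial derivatives give
\begin{equation}\label{e2}
E_j(\tau;\rho\geq\rho')\leq C_{\rho'}I_j(\tau).
\end{equation}

\emph{Step 2: the red-shift.} We first compute for $g_0$ at $\rho=0$. We write $\p_{\rm tan}$ for derivatives in $v$ and $y$. Fix a large constant $b$ such that $X_0=b\p_v-\p_\rho$ is future timelike. By \eqref{ginv},
\[
K^{X_0}[u]=2(\p_\rho u)^2+O\big(|\p u|\,|\p_{\rm tan}u|+u^2\big).
\]
The vector $\nabla\rho=\frac2\kappa\p_v$ is future null, so $T[u](\nabla\rho,X_0)\geq c(|\p_{\rm tan}u|^2+u^2)$. For $X_\lambda=(1+\lambda\rho)X_0$ with $\lambda$ large, it follows that
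\begin{equation}\label{red}
K^{X_\lambda}[u]\geq(\p_\rho u)^2+\tfrac c2\lambda\big(|\p_{\rm tan}u|^2+u^2\big)\quad\hbox{at }\rho=0.
\end{equation}
Note that $X_\lambda=X_0$ at $\rho=0$ for every $\lambda$.

Let $u_\alpha$, $|\alpha|\leq j$, be the functions obtained by applying to $u$ at most $j$ vector fields chosen among $\p_\rho$, $\p_v$ and a finite family that spans $TB$. Let $\alpha_\rho$ be the number of factors $\p_\rho$. The coefficients of $\p_\rho^2$ and $\p_v\p_\rho$ in \eqref{ginv} are $4\rho$ and a constant. Hence
\[
-Pu_\alpha=-4\alpha_\rho\,\p_\rho u_\alpha+O\Big(\sum_{|\alpha'|\leq j}|\p_{\rm tan}u_{\alpha'}|+|u_{\alpha'}|\Big).
\]
We multiply this by $X_0u_\alpha$. The first term contributes $4\alpha_\rho(\p_\rho u_\alpha)^2\geq0$. All other terms are absorbed by \eqref{red} if $\lambda$ is large. Thus
\[
\sum_{|\alpha|\leq j}\Big(K^{X_\lambda}[u_\alpha]-(Pu_\alpha)X_\lambda u_\alpha\Big)\geq c'\sum_{|\alpha|\leq j}\big(|\p u_\alpha|^2+u_\alpha^2\big)
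\]
at $\rho=0$. By continuity this inequality, with a smaller $c'$, persists for $|\rho|\leq2\rho'$ if $\rho'$ is small, and for the metric $g$ if $\tau$ is large.

Let $\zeta(\rho)$ equal $1$ for $\rho\leq\rho'$ and $0$ for $\rho\geq2\rho'$. Let $J_j(\tau)$ be the sum of the $\zeta X_\lambda$-energies of the $u_\alpha$ in $\rho\geq-\rho'$. For $\tau$ large, $\rho=-\rho'$ is a spacelike future boundary. By \eqref{div} and \eqref{e2},
\[
J_j'+c''J_j\leq CE_j(\tau;\rho\geq\rho')\leq CI_j.
\]
Now $E_j(\tau;\rho\geq-\rho')\leq C(J_j+I_j)$, and $D\subset\{\rho\geq-\rho'\}$ for $\tau$ large. Combining this with \eqref{e1}, we obtain
\[
E_j(\tau;\rho\geq-\rho')\leq CE_j(s)+C\int_s^\tau e(\tau')E_j(\tau';\rho\geq-\rho')\,d\tau'.
\]
Since $e$ is integrable, Gronwall's inequality gives $E_j(\tau;\rho\geq-\rho')\leq CE_j(s)$.

\smallskip
\emph{Step 3: the rest of the interior.} On $-\rho_1\leq\rho\leq-\rho'$ the covector $d\rho$ is uniformly timelike for $\tau$ large. Hence there is $\tau_1$ such that the whole slice at time $\tau$ lies in the domain of dependence of the part $\rho\geq-\rho'$ of the slice at time $\tau-\tau_1$. The energy estimate on time intervals of length at most $\tau_1$ then gives $E_j(\tau)\leq CE_j(s)$ for all $\tau\geq s$. \qed

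\end{document}
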